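\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.4cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tri}{\triangleright}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Wh}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\SAut}{\Sigma\!\Aut}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp stability for partially symmetric automorphism groups]{Sharp rational stability ranges for groups of partially symmetric automorphisms of free groups}
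\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\SAut_n^m$ be the group of automorphisms of the free group $F_{n+m}$ that permute the conjugacy classes of $m$ basis elements and their inverses. We prove that its $i$th rational homology is stable in $n$ for $n>i$, whatever the value of $m$, and stable in $m$ for $m\ge i$, whatever the value of $n$. The first statement also holds for the pure groups, and is optimal for every $m\ge1$. The second is optimal for $n=1$, and its slope is optimal for every $n\ge1$. The case $m=0$ says that $H_i(\Aut(F_n);\Q)=0$ for $0<i<n$, which improves the range $n\ge5(i+1)/4$ of Hatcher and Vogtmann.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a basis $x_1,\dots,x_{n+m}$ of the free group $F_{n+m}$. The group $\SAut_n^m$ of \emph{partially symmetric} automorphisms consists of the automorphisms that permute the conjugacy classes of $x_1^{\pm1},\dots,x_m^{\pm1}$. The \emph{pure} group $P\SAut_n^m$ is the subgroup fixing each of these classes, and the quotient is the group $W_m$ of signed permutations. We fix a subgroup $W\le W_m$ and write $G_n^m$ for its preimage in $\SAut_n^m$. Adjoining a basis element of either kind gives inclusions $G_n^m\to G_{n+1}^m$ and $\SAut_n^m\to\SAut_n^{m+1}$. In this paper we find sharp ranges in which these induce isomorphisms in homology. All homology and cohomology is rational unless stated otherwise.

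The following was known. Zaremsky \cite{Zar} proved that $H_i(G_n^m)$ is stable in $n$ for $n\ge(3(i+1)+m)/2$, and that $H_i(\SAut_n^m)$ is stable in $m$ for $m>(3i-1)/2$. He suggested that the second range should have slope one, and asked whether the stable homology is always trivial. A theorem of Hatcher and Wahl \cite[Theorem~1.1]{HW}, applied to connected sums of solid tori and copies of $S^1\times S^2$, gives integral stability of $\SAut_n^m$ for $n\ge2i+2$ and for $m\ge 2i+2$. The groups $\SAut_0^m$ are rationally acyclic \cite{Gri,Wil}. For $\Aut(F_n)=\SAut_n^0$, Hatcher and Vogtmann \cite{HVa,HVb} proved rational stability for $n\ge5(i+1)/4$, and Galatius \cite{Gal} showed that the stable rational homology is trivial. This is still the vanishing range recorded in the recent paper \cite{GVW}, which also has the latest low rank computations.

Our main result is the following.

\begin{theorem}[Stability in $n$]\label{thm:n}
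For all $m\ge0$, $W\le W_m$ and $i\ge0$, the map
$$H_i(G_n^m;\Q)\to H_i(G_{n+1}^m;\Q)$$
is an isomorphism for $n>i$ and a surjection for $n=i$.
\end{theorem}

\begin{corollary*}
$H_i(\Aut(F_n);\Q)=H_i(\Out(F_n);\Q)=0$ for $0<i<n$.
\end{corollary*}

The corollary follows from Galatius' theorem and the surjectivity of $H_*(\Aut(F_n))\to H_*(\Out(F_n))$ \cite[Theorem~2.4]{CHKV}. Rational coefficients matter here: with $\mathbb F_2$ coefficients the optimal slope for $\Aut(F_n)$ is $2/3$ \cite{Wan}.

Each of $x_1,\dots,x_m$ determines an Euler class $e_j\in H^2(P\SAut_n^m)$, and $W_m$ acts on these by signed permutations. It follows quickly from \cite{HW} and \cite{Gal} that they generate the stable cohomology freely, so the answer to Zaremsky's question is no. We determine exactly when each stable class appears.

\begin{theorem}[Stable classes]\label{thm:euler}
The map $\Q[e_1,\dots,e_m]^W\to H^*(G_n^m;\Q)$ is bijective in degrees less than $n$, injective in degree $n$, and zero in degrees greater than $n$.
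\end{theorem}

This shows that Theorem~\ref{thm:n} is optimal for every $m\ge1$ and every $W$. Indeed, if $i$ is a positive multiple of $4$ then $\sum_je_j^{i/2}$ is invariant, so $H_i(G_{i-1}^m)\to H_i(G_i^m)$ is not surjective. Moreover $H_4(G_4^m)\to H_4(G_5^m)$ is never injective, because $\Aut(F_n)$ is a retract of $G_n^m$, compatibly with stabilization, and $H_4(\Aut(F_4))=\Q$ \cite{HVb}. For $m=0$ the last example shows that the bound is attained, but we do not know whether the slope is optimal in that case. (The subgroup $W$ must not vary with $n$, as Theorem~\ref{thm:euler} shows; this is implicit in \cite{Zar}.)

For the other parameter we prove the following.

\begin{theorem}[Stability in $m$]\label{thm:m}
For all $n\ge0$ and $i\ge0$, the map
$$H_i(\SAut_n^m;\Q)\to H_i(\SAut_n^{m+1};\Q)$$
is injective, and it is an isomorphism for $m\ge i$. It is not surjective when $n=1$ and $i=m+1$ is divisible by $4$. For each $n\ge1$ there are infinitely many $m$ for which it is not surjective when $i=m+2n$.
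\end{theorem}

In Section~\ref{sec:complex} we use Zaremsky's Generalized Degree Theorem to get a small cochain complex, which is freely generated by connected pieces. The only pieces that could obstruct slope one are trees, and the Tree Theorem, Theorem~\ref{thm:tree}, says that they do not. This reduction is an elementary rational instance of the cellular approach to stability of \cite{GKRW}; compare \cite{KMP}. In Section~\ref{sec:eval} we evaluate cochains in symplectic Lie algebras. In Section~\ref{sec:stab} we deduce the three theorems above from the Tree Theorem, which is proved in Section~\ref{sec:trees}.

\section{Auter space and the degree complex}\label{sec:complex}

A \emph{graph of type $(n,m)$} is a finite connected graph $\Gamma$ of rank $n+m$ with a basepoint $p$ and $m$ disjoint embedded \emph{circles} missing $p$. All vertices other than $p$ are at least trivalent, and $p$ may be univalent. A \emph{marking} is an isomorphism $F_{n+m}\to\pi_1(\Gamma,p)$ under which the circles represent the conjugacy classes of $x_1,\dots,x_m$. It labels and orients the circles. A forest $\Phi\subseteq\Gamma$ is \emph{admissible} if $\Gamma/\Phi$ is again of type $(n,m)$.

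Let $X$ be the realization of the poset of marked graphs under admissible collapses. The group $\SAut_n^m$ acts on $X$ with finite stabilizers and compact quotient. The space $X$ is a union of cubes $(\Gamma,\Phi)$ of dimension $|\Phi|$, whose faces are obtained by deleting edges from $\Phi$ or collapsing them. The half-edges at $p$ are called \emph{hairs}. The \emph{degree} of $\Gamma$ (the weighted degree of \cite{Zar}) is
$$\deg\Gamma=2n+m-\val(p)=\sum_{v\ne p}(\val(v)-2)-m.$$
Let $X_k$ be the subcomplex spanned by the graphs of degree at most $k$. If $\Gamma$ has $V$ vertices other than $p$, then an admissible forest has at most $V-m\le\deg\Gamma$ edges. So $\dim X_k\le k$, and $\dim X\le2n+m-1$ if $n+m>0$.

\begin{proposition}[Connectivity \cite{HVa,BCV,Zar}]\label{prop:degree}
The space $X$ is contractible, and $X_k$ is $(k-1)$-connected for every $k\ge0$.
\end{proposition}

\begin{proof}
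For $k<2n+m-1$ the basepoint is at least bivalent, so $X_k$ is the complex $\nabla K_{n,k}^m$ of \cite{Zar}. The Generalized Degree Theorem of that paper states that it is $(k-1)$-connected. For larger $k$ we have $X_k=X$. Attaching a new edge at $p$ and moving $p$ to its free end, unless $p$ is already univalent, is a poset map $s$ with $s(\Gamma)\ge\Gamma$. Its image is isomorphic to the complex $\Delta K_n^m$ of \cite{Zar}, in which $p$ is at least bivalent and may lie on a circle. That complex is contractible by \cite[Section~3]{BCV}.
\end{proof}

Write $G=G_n^m$. The cohomology of the pair $(X_k/G,X_{k-1}/G)$ vanishes below dimension $k$ by Proposition~\ref{prop:degree}, and above it for dimension reasons. Hence the groups
$$C^k=H^k(X_k/G,X_{k-1}/G)$$
form a cochain complex $(C^*,d)$ that computes $H^*(G)$. We now describe it for $G=P\SAut_n^m$. The general case is obtained by taking $W$-coinvariants.

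\medskip\noindent\textbf{Diagrams:} The space $C^k$ is spanned by the isomorphism classes of oriented $k$-cubes $(\Gamma,\Phi)$ with $\deg\Gamma=k$. We call these \emph{diagrams}. In a diagram all vertices other than $p$ are trivalent, $\Phi$ contains all but one edge of each circle, and each component of $\Phi$ contains either $p$ or the vertices of one circle. A vertex off the circles \emph{points} along the edge of $\Phi$ that leads toward $p$ or a circle. A vertex on a circle points along the circle, in its direction. An edge along which no vertex points is \emph{free}.

A cube is oriented by an ordering of $\Phi$. If we put the omitted circle edges first, in the order of their labels, this becomes an ordering of the vertices other than $p$. Now list all half-edges in two ways: edge by edge, or hairs first and then vertex by vertex, starting each vertex with its outgoing half-edge. Edges contribute pairs and vertices contribute triples. Comparing the two lists, we see that an orientation is the same as an ordering of the hairs, an ordering of the two incoming half-edges at each vertex, and a direction on each free edge, each transposition changing the sign. This is the dictionary of Conant and Vogtmann \cite{CV}.

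A diagram can therefore be read as a formal expression in a Lie algebra $\g$ and a tensor $r=\sum_iu_i\otimes v_i\in\Lambda^2\g$. Put $r$ on each free edge and a bracket at each vertex off the circles. Multiply the elements arriving at a circle in $|U\g|=U\g/[U\g,U\g]$, and multiply those arriving at $p$ in $\Lambda\g$.

The relations in $C^k$ are the coboundaries of the $(k-1)$-cubes of degree $k$. Those in which $\Phi$ omits two edges of one circle say that the choice of omitted edge is immaterial. The others are as follows.
\begin{enumerate}
\item[(J)] The graph has one $4$-valent vertex other than $p$. Its three blow-ups give the Jacobi identity, or the identity $[a,b]=ab-ba$ if it lies on a circle.
\item[(R)] The graph is trivalent away from $p$, and $\Phi$ has a component $S$, possibly a single vertex, that misses $p$ and the circles. Fix a cyclic order at each vertex of $S$, and direct the edges leaving $S$ outward. For a half-edge $\alpha$ leaving $S$, let $\Gamma_\alpha$ be the result of making all vertices of $S$ point toward $\alpha$. Then $\sum_\alpha\Gamma_\alpha=0$, where $\alpha$ runs over those half-edges whose edge does not return to $S$.
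\end{enumerate}
The signs in (J) are as stated because the three blow-ups differ by $3$-cycles of half-edges. In (R), moving $\alpha$ along a path through $\ell$ vertices permutes $\ell$ vertices cyclically and reverses $\ell-1$ edges, and these two signs cancel. When $S$ is one vertex, (R) is the classical Yang--Baxter equation for $r$, or the equation $\sum_i[u_i,v_i]=0$ if the vertex carries a loop.

The differential $d$ is the sum of the blow-ups at $p$ that create one trivalent vertex. It joins two hairs at a new vertex pointing to a new hair. Up to a sign depending only on $n,m,k$, it is the Chevalley--Eilenberg boundary of $\Lambda\g$.

\medskip\noindent\textbf{Blocks:} A graph is the wedge of the closures of the components of $\Gamma\setminus\{p\}$, which we call its \emph{blocks}. Each relation involves one block only. So the sum of the complexes $C^*$ over all types is the graded symmetric algebra on the space of blocks, with the labels of the circles distributed among the factors. We have $d=d_1+d_2$, where $d_1$ joins two hairs of one block and $d_2$ joins hairs of different blocks. Wedging at $p$ is cellular and adds degrees, so it makes the dual chain complexes into a differential graded algebra.

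The \emph{genus} $g$ of a block is its first Betti number after the hairs are separated and the circles are collapsed to points. A block of type $(n,m)$ with $h$ hairs has $n=g+h-1$, so
\begin{equation}\label{eq:deg}
\deg=n+m+g-1.
\end{equation}
There are two blocks of degree zero: the \emph{loop} $r$, and the \emph{lollipop}, which is a circle joined to $p$ by one edge. The two stabilization maps wedge on a loop and a lollipop respectively. On cochains, the first sends $r^qD$ to $2q\,r^{q-1}D$ if $D$ has no loop. It is therefore surjective, with kernel spanned by the diagrams having no loop. The same holds for lollipops and the groups $\SAut_n^m$.

A block without circles is a \emph{tree} if $g=0$ and a \emph{wheel} if $g=1$. Let $\T_h$ and $\Wh_h$ be the spaces of trees and wheels with $h$ hairs. The loop spans $\T_2$. We have $\T_3=0$, since the three terms of (R) are equal in that case.

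\begin{theorem}[Tree Theorem]\label{thm:tree}
The map $d_1\colon\T_h\to\Wh_{h-1}$ is injective for all $h\ge3$.
\end{theorem}

\section{Evaluating diagrams}\label{sec:eval}

Vector spaces may now be $\Z/2$-graded, and we allow coefficients in a Grassmann algebra. Multilinear identities are written for even elements and extended by the Koszul sign rule. An alternating form is written as a function of one odd variable $\xi$.

A \emph{pre-Lie algebra} has a product $\tri$ such that, with $L_ab=a\tri b$ and $[a,b]=a\tri b-b\tri a$, we have $L_{[a,b]}=[L_a,L_b]$. The commutator is then a Lie bracket. Put $R_ab=b\tri a$, so that $\ad_a=L_a-R_a$. The defining identity is equivalent to
\begin{equation}\label{eq:R}
R_{a\tri b}=L_aR_b-R_b\ad_a.
\end{equation}
A \emph{symplectic Lie algebra} is a finite-dimensional Lie algebra $\g$ with a nondegenerate alternating form $\omega$ satisfying $\omega([a,b],c)+\omega([b,c],a)+\omega([c,a],b)=0$. The formula
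$$\omega(a\tri b,c)=-\omega(b,[a,c])$$
defines a pre-Lie product on $\g$ whose commutator is the bracket \cite{Chu}. The adjoint of $L_a$ is $-\ad_a$, and $R_a$ is self-adjoint. Conversely, a finite-dimensional pre-Lie algebra $A$ is a pre-Lie subalgebra of the symplectic Lie algebra $T^*A=A\ltimes A^*$. Here $a\in A$ acts on $A^*$ by $-L_a^T$, and $\omega(a+\alpha,b+\beta)=\alpha(b)-\beta(a)$.

We evaluate diagrams in $(\g,\omega)$ by taking $r=\omega^{-1}$ and using $\omega$ to identify multivectors with alternating forms. Each vertex off the circles then carries the form $\omega([a,b],c)$, with $c$ on its outgoing half-edge. Given inputs $a,b$ on any two of its half-edges, it outputs $\pm[a,b]$, $\pm a\tri b$ or $\pm b\tri a$ on the third. Thus a branch of a diagram that is a tree evaluates to a pre-Lie expression in $\xi$. A wheel evaluates, up to sign, to the trace of a product of operators $L_a$, $R_a$ and $\ad_a$, where the $a$ are the values of its branches. The new vertex created by $d_1$ contributes the operator $R_\xi$.

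\begin{lemma}[Evaluation]\label{lem:eval}
Evaluation is well defined on blocks of genus zero. On wheels it respects all relations up to terms $\pm\tr(\ad_{a_1}\cdots\ad_{a_k})$, where the $a_i$ are values of branches.
\end{lemma}

\begin{proof}
Relation (J) is clear. For (R), give each half-edge $\alpha$ leaving $S$ an input $a_\alpha$, and let $S_\alpha$ be the Lie word in the other inputs that is output at $\alpha$. Sum the cocycle identity for $\omega$ over the vertices of $S$. The two terms belonging to each edge of $S$ cancel, leaving $\sum_\alpha\omega(S_\alpha,a_\alpha)=0$. This is (R), with the sum extended over \emph{all} $\alpha$. In genus zero there are no extra terms. In a wheel an extra term has all vertices of the cycle pointing the same way around it, and so is a trace of the stated form.
\end{proof}

Let $P$ be the free pre-Lie algebra on one odd generator $\xi$, graded by \emph{weight} (the number of occurrences of $\xi$). Put $\zeta=\xi\tri\xi$. For $f\in\T_h$ let $\nabla f\in P_{h-1}$ be the sum, over the hairs of $f$, of the expressions output at that hair. This is well defined, as we see by evaluating in $T^*A$, where $A=P/P_{\ge h}$, with one hair in $A^*$ and the others in $A$. The next lemma amounts to identifying trees with Chapoton's anticyclic pre-Lie operad \cite{Cha}.

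\begin{lemma}[Trees and pre-Lie algebras]\label{lem:faithful}
The map $\nabla\colon\T_h\to P_{h-1}$ is injective.
\end{lemma}

\begin{proof}
Let $\T(h)$ be the space of trees with hairs labelled $0,\dots,h-1$. Reading the output at hair $0$ gives a map $\mathrm{ev}$ from $\T(h)$ to the multilinear part of the free pre-Lie algebra on $h-1$ generators. We can identify $\T_h$ with the alternating part of $\T(h)$, and $\nabla$ is then $h\cdot\mathrm{ev}$ with $\xi$ substituted for each generator. So it suffices to prove that $\mathrm{ev}$ is an isomorphism.

Call a tree \emph{descending} if no vertex points toward hair $0$. Up to sign, descending trees correspond bijectively to parenthesized multilinear words in $\tri$. They span $\T(h)$. Indeed, if a vertex $v$ points toward hair $0$, delete its edge from $\Phi$ and apply (R) to the component $S$ containing $v$. All vertices of $S$ pointed toward hair $0$, so each of the other terms has fewer such vertices.

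Now (J) rewrites the descending trees for $a\tri(b\tri c)-b\tri(a\tri c)$, inside any larger word, as one tree for $[a,b]\tri c$. No vertex of this tree points to the vertex $[a,b]$, and (R) at that vertex turns it into $(a\tri b-b\tri a)\tri c$. Hence the map from words to $\T(h)$ factors through the free pre-Lie algebra. It is surjective and is split by $\mathrm{ev}$, so the two are inverse.
\end{proof}

\section{Homological stability}\label{sec:stab}

In this section we assume the Tree Theorem. Since $H_*(G_n^m)=H_*(P\SAut_n^m)_W$, it is enough to prove Theorems~\ref{thm:n} and~\ref{thm:euler} for the pure groups.

\begin{proof}[Proof of Theorem~\ref{thm:n}]
The relative cohomology of $(P\SAut_n^m,P\SAut_{n-1}^m)$ is computed by the subcomplex spanned by diagrams with no loop. Filter it by the number of blocks. The associated graded complex has differential $d_1$, so its cohomology is the graded symmetric algebra on the $d_1$-cohomology of the blocks other than the loop. By \eqref{eq:deg}, a block of type $(n',m')$ has degree at least $n'$ unless it is a tree. By the Tree Theorem, trees contribute nothing. Degrees and types add, so the relative cohomology vanishes in degrees less than $n$. The theorem follows from the long exact sequence.
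\end{proof}

\medskip\noindent\textbf{Euler classes:} Let $A_{n,m}$ be the group of tuples $(\phi,w_1,\dots,w_m)$ with $\phi\in P\SAut_n^m$ and $\phi(x_j)=w_jx_jw_j^{-1}$. It is a central extension of $P\SAut_n^m$ by $\Z^m$ \cite{JW}, and $e_1,\dots,e_m$ are the components of the extension class. By \cite[Theorem~1.1(ii)]{HW} we have $H_i(A_{n,m})\cong H_i(\Aut(F_n))$ for $n\ge2i+4$, and by \cite{Gal} this vanishes for $i>0$ and $n$ large. The fibration
$$BA_{n,m}\to BP\SAut_n^m\to(\mathbb{CP}^\infty)^m$$
then shows that $\Q[e_1,\dots,e_m]\to H^*(P\SAut_n^m)$ is bijective in any given degree once $n$ is large.

To see where these classes vanish we give other representatives for the stable cohomology. They are modelled on the bi-invariant forms $\tr(\xi^{2j+1})$ and on Kontsevich's combinatorial forms \cite{Kon}, and the resulting vanishing resembles Looijenga's theorem on tautological classes \cite{Loo}. In the formal notation of Section~\ref{sec:complex}, let $\xi$ stand for a free edge with one end a hair. For $J=(j_1,\dots,j_m)$ with $j_s\ge0$ and $\sum j_s=j$, put
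$$c_J=|\xi^{2j_1+1}|\otimes\cdots\otimes|\xi^{2j_m+1}|.$$
In this diagram the $s$th circle is joined directly to $p$ by $2j_s+1$ edges, which we call \emph{legs}. It has type $(2j,m)$ and degree $2j$.

\begin{lemma}[Cocycles]\label{lem:cocycle}
For every $q\ge0$ the diagram $r^qc_J$ is a cocycle.
\end{lemma}

\begin{proof}
Group the terms of the coboundary according to the two hairs that are joined. If both belong to loops, the new block vanishes, since $\sum[u_i,v_i]=0$ and $\T_3=0$.

Suppose one belongs to a loop and one to a leg. The new vertex has two hairs, and the two terms of (R) in which it points to a hair are equal. So it may be made to point to the circle, at the cost of a factor $-1/2$. These terms therefore sum to a multiple of the image of $c_J$ under the derivation $\xi\mapsto[\xi,\xi]$. This image is zero, because $|\xi^k|=0$ for even $k>0$.

Finally suppose both belong to legs. By (R), the new vertex can be made to point to one or the other of the two legs. Up to a constant, the total is then the sum over ordered pairs of distinct legs $(\alpha,\beta)$, and over $i$, of $r^qc_J$ with $\xi$ replaced by $[\xi,u_i]$ at $\alpha$ and by $v_i$ at $\beta$. Fix $\beta$. Cyclic words are annihilated by $\ad_{u_i}$, so the sum over $\alpha\ne\beta$ is minus the term with $\sum_i[v_i,u_i]$ at $\beta$. This is zero.
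\end{proof}

\begin{lemma}[Independence]\label{lem:indep}
For fixed $j$, the classes of the $c_J$ are linearly independent in $H^{2j}(P\SAut_{2j}^m)$.
\end{lemma}

\begin{proof}
Let $A=P/P_{\ge3}$, which is spanned by $\xi$ and $\zeta=\frac12[\xi,\xi]$. Then $UA=\Q[\xi]$, and $|UA|$ has basis $1,|\xi|,|\xi^3|,\dots$. Evaluating in $T^*A$ with all hairs equal to $\xi$, a block of genus zero with one circle gives an element of $|UA|$. Let $z_j$ be the functional on diagrams of type $(2j,1)$ and degree $2j$ that takes the coefficient of $|\xi^{2j+1}|$ on such blocks, and vanishes on all other diagrams. It is nonzero on the block $|\xi^{2j+1}|$.

We claim that $z_j$ is a cycle. A coboundary contains a single block of genus zero only when $d_2$ joins a genus zero block $f_1$ containing the circle to a tree $f_2$. The value of the result is, up to sign, that of $f_1$ with one $\xi$ at a time replaced by $\nabla f_2\tri\xi$. This element of $A$ is zero unless $f_2$ is the loop. In that case we are applying a multiple of the derivation $\xi\mapsto\zeta$ of $A$ to the value of $f_1$. That value has weight $2j>0$ in $|UA|$, so it is zero. This proves the claim.

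The products $z_{j_1}\cdots z_{j_m}$ are therefore cycles, and their pairing with the $c_J$ is diagonal with nonzero diagonal entries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
The statements in degrees at most $n$ follow from Theorem~\ref{thm:n} and the computation for large $n$. Now fix $j$ and take $q$ large. The cocycles $r^qc_J$ restrict to nonzero multiples of the $c_J$ in type $(2j,m)$, so their classes are independent. Their number is the number of monomials of degree $j$ in $e_1,\dots,e_m$, so they form a basis of $H^{2j}(P\SAut_{2j+q}^m)$. Since $c_J$ has no loop, they all restrict to zero on $P\SAut_n^m$ for $n<2j$. Hence so does every polynomial of cohomological degree $2j$ in the Euler classes.
\end{proof}

\medskip\noindent\textbf{Stability in $m$:} For $1\le j\le m$ let $\pi_j$ be the endomorphism of $P\SAut_n^m$ that first passes to the quotient of $F_{n+m}$ by $x_j$, and then extends the resulting automorphism by $x_j\mapsto x_j$. These are commuting idempotents. Let $V^m\subseteq H_i(P\SAut_n^m)$ be the intersection of their kernels on homology. Decomposing into simultaneous eigenspaces gives one copy of $V^{|S|}$ for each subset $S\subseteq\{1,\dots,m\}$, namely the subspace killed by $\pi_j$ for $j\in S$ and fixed by the others. Inverting $x_j$ acts trivially on the image of $\pi_j$. Taking coinvariants, we get
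\begin{equation}\label{eq:split}
H_i(\SAut_n^m)=\bigoplus_{s\le m}(V^s)_{W_s},
\end{equation}
and stabilization in $m$ is the inclusion of summands. This argument goes back to Dold \cite{Dol}.

For sharpness we use some explicit cycles. Suppose every vertex of $\Gamma$ other than $p$ is trivalent and lies on a circle, and each circle has one or three vertices. Call circles of the second kind \emph{triangles}, and let $q$ be their number. Admissible forests lie in the triangles, so the cubes $(\Gamma,\Phi)$ make up a product of $q$ two-simplices. This gives a $2q$-chain $[\Gamma]$ in $X/\SAut_n^m$. On each boundary face some circle has two vertices, and exchanging its two edges reverses the orientation of that face. So $[\Gamma]$ is a cycle. It is nonzero as a chain provided every automorphism of $\Gamma$ acts on the cyclic orders of the triangles with total sign $+1$. Sliding two of the three attaching points around each triangle gives a $2q$-torus, whose fundamental class maps to $2^q[\Gamma]$.

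\begin{proof}[Proof of Theorem~\ref{thm:m}]
Injectivity follows from \eqref{eq:split}. The relative cohomology of the pair $(\SAut_n^m,\SAut_n^{m-1})$ is computed by the diagrams with no lollipop block. We claim that the space of blocks of type $(0,m)$ is zero for $m\ge2$. By induction on $m$, this space is the whole relative complex for $n=0$. It lies in a single degree by \eqref{eq:deg}, and the complex is acyclic because the groups $\SAut_0^m$ are \cite{Gri,Wil}. The claim follows. So every remaining block other than the lollipop has type $(n',m')$ with $n'\ge1$, and by \eqref{eq:deg} it has degree at least $m'$. The relative complex is thus zero in degrees less than $m$, which gives the stable range.

Next fix $n\ge1$ and $\ell\ge2$. Take $n$ cycles of length $2\ell$. Join $p$ to the first, and each to the next, by an edge, so that the two joining edges on a cycle meet it at adjacent vertices. Attach a lollipop at every other remaining vertex of the cycles as well, so that all $2\ell n$ of their vertices are trivalent, and replace each of these vertices by a triangle. The resulting graph $\Gamma$ has $q=2\ell n$ and $m=2q-2n+1$. Apart from flips of lollipops, its only symmetry is the reflection of the last cycle, which has sign $(-1)^{2\ell}$. So $[\Gamma]$ is a nonzero cycle in the top dimension $2q=2n+m-1$. It follows that $H_{2n+m-1}(\SAut_n^m)\ne0$, whereas $H_{2n+m-1}(\SAut_n^{m-1})=0$ for dimension reasons. This is the last assertion of the theorem.

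Finally let $n=1$, let $q>0$ be even, and put $m=2q$. Let $\Gamma$ be a cycle of $q$ triangles, each carrying a lollipop, with $p$ subdividing one of the edges between triangles. Forgetting the basepoint maps $X/\SAut_1^m$ to the analogous orbit space of unbased graphs. This has dimension at most $m$, since such a graph has at most $2m$ vertices. Rotations of the unbased graph have sign $+1$ and reflections have sign $(-1)^q=+1$. So $[\Gamma]$ maps to a nonzero top-dimensional cycle, and hence is nonzero in $H_m(\SAut_1^m)$.

Mark $\Gamma$ so that $x_j$ is the $j$th triangle and $x_{q+j}$ is its lollipop, for $1\le j\le q$. The torus of $\Gamma$ comes from a subgroup $\Z^m\le P\SAut_1^m$, one of whose basis elements is the automorphism conjugating only $x_{q+j}$ by $x_j$. Both $\pi_j$ and $\pi_{q+j}$ kill this element, so they kill the fundamental class of $\Z^m$. Thus the class of $[\Gamma]$ lies in the summand $s=m$ of \eqref{eq:split}, and it does not come from $\SAut_1^{m-1}$.
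\end{proof}

\section{The Tree Theorem}\label{sec:trees}

It remains to prove Theorem~\ref{thm:tree}. We construct functionals on wheels, and show that on $d_1f$ they compute the result of pruning branches from $f$. We then show that an element of $P$ killed by all the pruning operators has weight at most two. Pruning is dual to an assembly map in the sense of \cite{CHKV}. The outcome resembles the theorem of Dotsenko and Laubie \cite{DL} that the reduced divergence of rooted trees kills only Lie elements, although the target of our map is different and we do not use their result.

\subsection{A functional on wheels}

Fix $N\ge2$. Write each $N\times N$ matrix as $a=a_-+a_+$, with $a_-$ lower triangular, $a_+$ upper triangular, and equal diagonals. Put
$$a\tri b=a_-b+ba_+.$$
The commutator of this product is $[a_-,b_-]-[a_+,b_+]$, the Lie bracket of the standard classical $r$-matrix \cite{STS}. So $a\mapsto a_-$ and $a\mapsto-a_+$ are representations of it, and $\tri$ is a pre-Lie product. Call this pre-Lie algebra $M$.

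Let $A'$ be any finite-dimensional pre-Lie algebra, with an even linear form $\chi$ that vanishes on commutators. Put $A=A'\times M$ and $V=\Q^N$. For $a\in A$ we write $\chi(a)$ for the value of $\chi$ on the first component, and $a_\pm$ for the parts of the second. For $t\in\Q$, extend the product to $A\oplus V$ by
$$a\tri v=(a_-+t\chi(a))v,\qquad v\tri a=(a_-+a_+)v,\qquad V\tri V=0.$$
This is pre-Lie. Indeed $a\mapsto a_-+t\chi(a)$ is a representation, and both sides of
$$[a,v]\tri b=a\tri(v\tri b)-v\tri(a\tri b)$$
equal $(b_-+b_+)(t\chi(a)-a_+)v$.

Let $\g_t=T^*(A\oplus V)$. For $a\in A$ the operators $L_a$, $R_a$ and $\ad_a$ preserve each of $A,A^*,V,V^*$. They are independent of $t$ on the first two, and on the others we have
\begin{equation}\label{eq:ops}
\begin{aligned}
L_a&=a_-+t\chi(a),&\ad_a&=-a_++t\chi(a)&&\text{on }V,\\
L_a&=a_+^T-t\chi(a),&\ad_a&=-a_-^T-t\chi(a)&&\text{on }V^*.
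\end{aligned}
\end{equation}
Let $J$ be the operator that is $1$ on $V$, is $-1$ on $V^*$, and is $0$ on $A\oplus A^*$. The $t$-derivatives of $L_a$ and $\ad_a$ are both $\chi(a)J$, and that of $R_a$ is zero.

\begin{lemma}[The functional $\Psi$]\label{lem:Psi}
For a wheel $w$, let $\Psi(w)$ be the derivative at $t=0$ of its value in $\g_t$, with all hairs in $A$. Then $\Psi$ is well defined on $\Wh_h$.
\end{lemma}

\begin{proof}
Branches take values in $A$, independently of $t$. By Lemma~\ref{lem:eval} it suffices to show that $\tr(\ad_{a_1}\cdots\ad_{a_k})$ is an even function of $t$ for $a_1,\dots,a_k\in A$. By \eqref{eq:ops} the factors are all upper triangular on $V$ and on $V^*$. If $\tau_i(a)$ is the common $i$th diagonal entry of $a_\pm$, the trace on $V\oplus V^*$ is
$$\sum_{i=1}^N\Big(\prod_{l}\big(t\chi(a_l)-\tau_i(a_l)\big)+\prod_{l}\big(-t\chi(a_l)-\tau_i(a_l)\big)\Big),$$
which is even in $t$.
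\end{proof}

Now let $\theta_1,\dots,\theta_N$ be Grassmann variables, and consider the odd element
$$\rho=\theta_1E_{2,1}+\theta_2E_{3,2}+\dots+\theta_{N-1}E_{N,N-1}+\theta_NE_{1,N}$$
of $M$. Take the special case $A'=\Q e$ with zero product, $\chi(e)=1$ and $t=1$. Then $L_e=\ad_e=J$ and $R_e=0$. For $y\in P_{N+1}$, the function $\omega(e,y(\xi))$ is an alternating form on $\g_1$. Regard it as a multivector, take its Chevalley--Eilenberg boundary, and evaluate the resulting form at $\xi=\rho$. We define $\eta_N(y)$ to be the coefficient of $\theta_1\cdots\theta_N$, and we extend $\eta_N$ by zero to the other weights. Since $\omega(e,[a,b])=\pm\omega(R_ea,b)=0$, the linear form $\eta_N$ vanishes on commutators.

If an edge of a tree $T$ is cut, the two sides evaluate to elements $a,b\in P$, and the value of $T$ is $\omega(a,b)$. Here the edges containing hairs are included. Write $\sum_{\rm cuts}$ for the sum over all edges and both choices of which side is $b$, extended linearly to combinations of trees.

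\begin{lemma}[Cutting formula]\label{lem:cut}
Suppose $f\in\T_h$ and $d_1f=0$. For all $A'$ and $\chi$ as above, and every odd element $\xi'$ of $A'$, we have
$$\sum_{\rm cuts}\chi(a(\xi'))\,\eta_N(b)=0.$$
\end{lemma}

\begin{proof}
We show that, up to an overall sign, the sum is the coefficient of $\theta_1\cdots\theta_N$ in $\Psi(d_1f)$ evaluated at $(\xi',\rho)$.

For a tree $T$, a term of $\Psi(d_1T)$ is given by a pair of hairs and a vertex $v$ of the resulting cycle, on whose operator the $t$-derivative falls. The new vertex contributes an operator $R$, so $v$ is a vertex of $T$. Cut the edge at $v$ that is not on the cycle, and let $b$ be the side containing $v$. Differentiating at $v$ has the effect of replacing the value $a$ of the other side by $\chi(a(\xi'))e$. The trace is now taken over $V\oplus V^*$ only, where at $t=0$ all other branches act through their components in $M$.

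Fix the cut, and sum over the pairs of hairs of $b$ whose connecting path passes through $v$. The result is $\chi(a(\xi'))$ times the boundary of $\omega(e,b)$, evaluated at $\rho$. Indeed the other pairs of hairs of $b$ contribute nothing to that boundary, since they leave $e$ multiplied by an element of $M$. Only cuts with $b$ of weight $N+1$ contribute to the required coefficient, so the Koszul sign for moving the boundary past $a$ is the same in all terms.
\end{proof}

\subsection{A nonzero value}

The following computation is the heart of the proof.

\begin{lemma}[The value of $\eta_N$]\label{lem:value}
For all $N\ge2$ we have $\eta_N(L_\xi^N\xi)=\pm(\lfloor N/2\rfloor+1)$.
\end{lemma}

\begin{proof}
Put $L=L_\xi$, $D=\ad_\xi$ and $b_k=L^k\xi$. Let $\delta_k$ be the linearization of $b_k$, so that $b_k(\xi+v)=b_k(\xi)+\delta_kv+\cdots$ for odd $v$. We have $R_{b_0}=L-D$ and $\delta_0=1$. Since $b_{k-1}$ has parity $k$, the identity \eqref{eq:R} and the Leibniz rule give
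$$R_{b_k}=LR_{b_{k-1}}-(-1)^kR_{b_{k-1}}D,\qquad\delta_k=L\delta_{k-1}+(-1)^kR_{b_{k-1}}.$$
All these operators are combinations of words $L^iD^j$, which we record as commutative monomials $\lambda^i\mu^j$. With $\Delta=\lambda^2-\mu^2$, induction gives $R_{b_{2k-1}}=\Delta^k$ and $R_{b_{2k}}=(\lambda-\mu)\Delta^k$, and then
\begin{equation}\label{eq:delta}
\delta_{2k-1}=\frac{\lambda^{2k}-\Delta^k}{\mu},\qquad\delta_{2k}=\lambda\delta_{2k-1}+\Delta^k.
\end{equation}

We have $\omega(e,b_N)=\pm\omega(\xi,Jb_{N-1})$. Since $J\rho=0$, joining two hairs of $b_{N-1}$ contributes nothing at $\xi=\rho$. The boundary is therefore $\pm\tr(J(L-D)\delta_{N-1})$. The operator $J$ commutes with $L$ and $D$. Moving the initial $D$ cyclically past $N-1$ odd factors, we are left with the trace of $J$ times the operator recorded by
$$(\lambda+(-1)^N\mu)\,\delta_{N-1}.$$
Let $\alpha$ and $\beta$ be the coefficients of $\lambda^{N-1}\mu$ and $\lambda\mu^{N-1}$ in this polynomial.

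On $V$ we have $L=\rho_-$ and $D=-\theta_NE_{1,N}$. The only word $L^iD^j$ of length $N$ with nonzero trace is $L^{N-1}D$, whose trace is $\kappa=-\theta_{N-1}\cdots\theta_1\theta_N$. On $V^*$ we have $L=\theta_NE_{N,1}$ and $D=-\rho_-^T$. Here the only such word is $LD^{N-1}$, whose trace is
$$(-1)^{N-1}\theta_N\theta_1\cdots\theta_{N-1}=(-1)^{N(N+1)/2}\kappa.$$
Hence $\eta_N(b_N)=\pm\big(\alpha-(-1)^{N(N+1)/2}\beta\big)$.

If $N=2k$, then \eqref{eq:delta} gives $\alpha=k$ and $\beta=(-1)^{k-1}$, and $(-1)^{N(N+1)/2}=(-1)^k$. If $N=2k+1$, it gives $\alpha=k-1$ and $\beta=2(-1)^k$, and $(-1)^{N(N+1)/2}=(-1)^{k+1}$. In both cases the result is $\pm(k+1)$.
\end{proof}

\subsection{Pruning}

A free pre-Lie algebra is spanned by rooted trees with vertices labelled by the generators, and $a\tri b$ is the sum of the graftings of $a$ onto the vertices of $b$ \cite{CL}. Adjoin an even generator $c$ to $P$, and divide by the span of the rooted trees in which some vertex labelled $c$ has a child. We get a pre-Lie algebra $P^c\supset P$ with $P^c\tri c=0$.

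The enveloping algebra of the Lie algebra $P^c$ acts on $P^c$ through $L$. A product of rooted trees sends $\xi$ to the tree in which they are all grafted onto the root $\xi$, plus trees whose root has fewer children. By the Poincar\'e--Birkhoff--Witt theorem, $u\mapsto u\cdot\xi$ therefore gives isomorphisms
\begin{equation}\label{eq:free}
UP\cong P,\qquad UP^c\oplus\Q c\cong P^c.
\end{equation}

Define the \emph{pruning operator} $\partial_N\colon P\to P^c$, of parity $N+1$, as follows. It sends a parenthesized word to the sum, over its subwords $b$, of the result of replacing $b$ by $\eta_N(b)c$. The whole word counts as a subword. This respects the pre-Lie identity. The only cuts to check are those at its inner product. They give $\eta_N(b\tri b')\,a\tri c=0$ for a term $a\tri(b\tri b')$, and $\eta_N([a,b])\,c\tri b'=0$ for the terms $[a,b]\tri b'$.

Since $\eta_N$ vanishes on commutators, $\partial_N$ is a derivation for the Lie bracket. It thus extends to a derivation $UP\to UP^c$. Because $P^c\tri c=0$, we have
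\begin{equation}\label{eq:prune}
\partial_N(u\cdot\xi)=\partial_N(u)\cdot\xi+\eta_N(u\cdot\xi)\,c.
\end{equation}

\begin{proposition}[Cocycles are killed by pruning]\label{prop:prune}
If $f\in\T_h$ and $d_1f=0$, then $\partial_N\nabla f=0$ for all $N\ge2$.
\end{proposition}

\begin{proof}
Let $B$ be the quotient of $P^c$ by the rooted trees with more than $h$ vertices, and take $A'=T^*B$. The operator $R_c$ vanishes on $B$, and hence on $B^*$, where it is the transpose. So $\chi=\omega(c,-)$ vanishes on commutators. Apply Lemma~\ref{lem:cut} with $\xi'=\xi+v$, where $v$ is an odd element of $B^*$ with Grassmann coefficients, and take the part linear in $v$.

A term is given by a cut together with a hair on the side $a$, at which we put $v$. It is the pairing of $v$ with the expression output at that hair, after the side $b$ has been replaced by $\eta_N(b)c$. Choosing the hair first and the cut second, we see that the sum is the pairing of $v$ with $\pm\partial_N\nabla f$. As $v$ is arbitrary, this element is zero.
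\end{proof}

\begin{proposition}[The kernel of pruning]\label{prop:kernel}
The subspace $K=\bigcap_{N\ge2}\ker\partial_N$ of $P$ is spanned by $\xi$ and $\zeta$.
\end{proposition}

\begin{proof}
These two elements lie in $K$, and they span $P_{\le2}$. Suppose $F\in K$ has weight $N+1\ge3$, and assume inductively that $K$ has nothing else in lower weights. Write $F=u\cdot\xi$, with $u\in UP$ of weight $N$. By \eqref{eq:free} and \eqref{eq:prune}, we have $\eta_N(F)=0$, and $\partial_{N'}u=0$ for all $N'\ge2$.

Symmetrization identifies $UP$ with $\Sym P$, and $UP^c$ with $\Sym P^c$, compatibly with derivations. The image of $\partial_{N'}$ lies in the part of $P^c$ that is linear in $c$. So on $\Sym P$ the operator $\partial_{N'}$ is the de~Rham differential $\Sym P\to\Sym P\otimes P$ followed by $1\otimes\partial_{N'}$. The de~Rham differential of $u$ therefore lies in $\Sym P\otimes K$, which in characteristic zero means that $u\in\Sym K$.

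By induction, $u$ lies in the enveloping algebra of the Lie algebra spanned by $\xi$ and $\zeta$. This is $\Q[\xi]$. Hence $F$ is a multiple of $L_\xi^N\xi$. Since $\eta_N(F)=0$, Lemma~\ref{lem:value} gives $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Since $\T_3=0$ we may assume $h\ge4$. If $f\in\T_h$ and $d_1f=0$, then $\nabla f\in K$ by Proposition~\ref{prop:prune}. It has weight $h-1\ge3$, so it is zero by Proposition~\ref{prop:kernel}. Now $f=0$ by Lemma~\ref{lem:faithful}.
\end{proof}

\begin{remark}[Concluding remarks]
Two questions about optimal ranges remain open. The classes that make Theorem~\ref{thm:n} sharp in infinitely many dimensions need at least one circle, so a better range could still hold for $\Aut(F_n)$ when $n$ is large. The next case is $H_n(\Aut(F_n))$, which is nonzero for $n=4$ and zero for $n=5,6,7$ \cite{GVW}. Second, for fixed $n\ge2$, Theorem~\ref{thm:m} shows that the best range of the form $m\ge i-c_n$ has $0\le c_n\le2n-1$, and we have not determined $c_n$.
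\end{remark}

\end{document}
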